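\documentclass[12pt]{amsart}
\usepackage{amssymb,times,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diam}{diam}

\title[Quasi-homomorphisms and stable lengths in $\Out(F_n)$]{Quasi-homomorphisms and stable lengths in\\ outer automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which Dehn twists in $\Out(F_n)$ have positive stable commutator length, and bound their stable commutator and torsion lengths away from zero. The proof rests on an extension theorem, which also decomposes the space of all homogeneous quasi-homomorphisms on $\Out(F_n)$ and gives a positivity criterion for arbitrary elements.
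\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group generated by finitely many elements of finite order. The commutator length and the torsion length of $g\in G$ are the least numbers of commutators and of torsion elements, respectively, with product $g$. Their growth rates along the powers of $g$ are the stable lengths $\|g\|_C$ and $\|g\|_T$. A non-zero homogeneous quasi-homomorphism $\varphi\colon G\to\R$ of defect $D(\varphi)$ gives
\begin{equation}\label{e:length}
\|g\|_C\geq\frac{|\varphi(g)|}{2D(\varphi)}\ ,\qquad \|g\|_T\geq\frac{|\varphi(g)|}{D(\varphi)}\ ,
\end{equation}
see Kotschick~\cite{K}. By Bavard's theorem~\cite{B}, $\|g\|_C=0$ if all such $\varphi$ vanish on $g$. In mapping class groups one knows exactly when this happens. Dehn twists, and more generally products of commuting right-handed twists, have positive stable commutator length~\cite{EK,K}, and Bestvina--Bromberg--Fujiwara~\cite{BBF2} settled the general case.

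We study the same problem for the outer automorphism group of the free group $F_n$ with basis $x_1,\ldots,x_n$, where $n\geq 3$. The known constructions of quasi-homomorphisms on this group~\cite{BFe1,HM3} are designed for elements of exponential growth. The familiar Dehn twists, namely the Nielsen transvections and the twists along a curve in an oriented surface, are conjugate to their inverses in $\Out(F_n)$, so no quasi-homomorphism detects them; compare~\cite{K2}. To our knowledge, no element of polynomial growth was known to have positive stable commutator length.

We solve the problem for all Dehn twists in Theorem~\ref{t:Dehn}. For a transvection
$$
\rho_w\colon x_n\mapsto x_nw\ ,\qquad x_i\mapsto x_i\quad(i<n)\ ,\qquad w\in F_{n-1}\ ,
$$
the answer is as follows. {\it If $w$ lies in a proper free factor of $F_{n-1}$, or is inverted by an automorphism of $F_{n-1}$, then the powers of $\rho_w$ have bounded commutator and torsion lengths. In all other cases both stable lengths are at least a positive constant depending only on $n$.}

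The main step is to prove that {\it a homogeneous quasi-homomorphism on $\Aut(F_{n-1})$ extends to $\Out(F_n)$ if and only if it vanishes on the transvections of $F_{n-1}$.} This is part of Theorem~\ref{t:main}, which describes the space $Q$ of all homogeneous quasi-homomorphisms:
\begin{equation}\label{e:sum}
Q(\Out(F_n))\cong\bigoplus_{k=2}^{n-2}Q_0(\Out(F_k))\ \oplus\ Q_0(\Aut(F_{n-1}))\ \oplus\ Q_0(\Out(F_n))\ .
\end{equation}
Here $Q_0$ consists of those which vanish on all stabilisers of free splittings, or of pointed free splittings in the case of $\Aut$. In Theorem~\ref{t:crit} we deduce that an arbitrary element has positive stable commutator length exactly when its restrictions to periodic free factors fail to cancel.

For the summands with $k\leq n-2$ we use the subfactor projections of Bestvina--Feighn~\cite{BFe2}. These do not see polynomial growth. The new geometric fact is that the projection to a free factor of corank one comes with a coarsely defined base point, and that the projection axioms continue to hold when this point is remembered. That is why $\Aut$ appears in~\eqref{e:sum}, and in this one rank only.

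\section{Quasi-homomorphisms}\label{s:q}

The defect of a map $\varphi\colon G\to\R$ is $D(\varphi)=\sup|\varphi(gg')-\varphi(g)-\varphi(g')|$. We write $Q(G)$ for the space of maps of finite defect which satisfy $\varphi(g^m)=m\varphi(g)$ for all $m\in\Z$. These are class functions, they are additive on commuting elements, and they descend to the quotient by any normal subgroup on which they vanish. We shall often use that $\varphi(g)=0$ if the powers of $g$ are products of boundedly many elements of a set on which $\varphi$ is bounded.

By the midpoint of a bounded subset of $\R$ we mean the average of its supremum and infimum.

\subsection{Quasi-cocycles}

A quasi-cocycle of defect at most $D$ on a $G$-set is an invariant antisymmetric function $h(x,y)$ with
$$
|h(x,y)+h(y,z)+h(z,x)|\leq D\ .
$$
The limit $\hat h(g)=\lim\frac1m h(x,g^mx)$ is independent of $x$. It defines an element of $Q(G)$ of defect at most $2D$, which vanishes on all point stabilisers. There is a converse:

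\begin{lem}\label{l:cocycle}
Suppose that $G$ acts on a connected graph with finitely many orbits of edges, and is generated by vertex stabilisers. There is a constant $L_0$ with the following property. If $\varphi\in Q(G)$ vanishes on all vertex stabilisers, then $\varphi=\hat h$ for a quasi-cocycle $h$ on the vertex set, of defect at most $4D(\varphi)$ and with $|h(x,y)|\leq L_0D(\varphi)\,d(x,y)$.
\end{lem}
\begin{proof}
Choose representatives of the orbits of vertices. Let $h(x,y)$ be the midpoint of the set of numbers $\varphi(g^{-1}g')$, where $g$ and $g'$ carry representatives to $x$ and $y$. This set has diameter at most $2D(\varphi)$, which gives all assertions but the last. For each orbit of edges fix one of the elements $g^{-1}g'$, and write it as a product of elements of vertex stabilisers. This bounds $h$ on edges by a fixed multiple of $D(\varphi)$. Now sum along a geodesic.
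\end{proof}

\subsection{Projection systems}\label{ss:proj}

Let $\Y$ be a set of connected graphs, and let $G$ act on their disjoint union. Suppose that for $X\neq Y$ we are given non-empty sets of vertices $\pi_Y(X)\subset Y$, equivariantly. Put $d_Y(X,Z)=\diam(\pi_Y(X)\cup\pi_Y(Z))$. The following axioms are those of~\cite{BBF1}.

\begin{defn}
These data form a projection system with constant $\xi$ if, for distinct $X,Y,Z$,
\begin{itemize}
\item[(P0)] $\diam\pi_Y(X)\leq\xi$,
\item[(P1)] $\min\{d_Y(X,Z),d_X(Y,Z)\}\leq\xi$,
\item[(P2)] for fixed $X$ and $Z$, only finitely many $Y$ have $d_Y(X,Z)>\xi$.
\end{itemize}
\end{defn}
For a vertex $x\in X$ we put $\pi_X(x)=\{x\}$ and $\pi_Y(x)=\pi_Y(X)$ if $Y\neq X$, and we extend the notation $d_Y$ accordingly.

The next construction is a variant of the one used by Hull--Osin~\cite{HO} for hyperbolically embedded subgroups. Its defect is bounded by the tripod argument of~\cite{BBFS}. It will matter that $K(g)$ in part (b) does not depend on the functions $h_Y$.

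\begin{prop}\label{p:ext}
Let $\Y$ be a projection system with constant $\xi$. Let $h_Y$ be a $G$-invariant family of antisymmetric functions on pairs of vertices of the graphs $Y$, of defect at most $D$ and with $|h_Y(x,y)|\leq L\,d(x,y)$. For each $K\geq K_0(\xi)$ there is a quasi-cocycle $H_K$ on the set of all vertices, with defect bounded in terms of $D,L,K,\xi$, such that the following hold.
\begin{itemize}
\item[(a)] If, for some vertex $x$, we have $d_Y(x,g^mx)\leq K$ for all $m$ and $Y$, then $\hat H_K(g)=0$. If this inequality holds for all $m$ and all $Y\neq Y_0$, where $gY_0=Y_0$, then $\hat H_K(g)=\hat h_{Y_0}(g)$.
\item[(b)] For each $g$ there is a $K(g)$, independent of the $h_Y$, such that
$$
\hat H_K(g)=\sum_{gY=Y}\hat h_Y(g)\qquad\text{for }K\geq K(g)\ .
$$
If the sum has more than one term, then all terms vanish.
\end{itemize}
\end{prop}
\begin{proof}
We use Theorem~4.1 and Lemma~4.13 of~\cite{BBFS}, see also Section~2.3 of~\cite{BBF3}. They allow us to change the projections equivariantly, by a Hausdorff distance of at most $\eta$, so that the axioms hold with a constant $\xi'$ and $d_Y(X,Z)>\xi'$ implies $\pi_X(Y)=\pi_X(Z)$. Here $\eta$ and $\xi'$ depend only on $\xi$. We work with the new projections. For all vertices $x$ and all $Y\neq Y'$ we have
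\begin{equation}\label{e:strong}
d_{Y'}(x,Y)>\xi'\quad\Longrightarrow\quad\pi_Y(x)=\pi_Y(Y')\ .
\end{equation}
Indeed, this is vacuous for $x\in Y$ and trivial for $x\in Y'$.

Let $K\geq K_0=\max\{\xi,2\xi'\}$, and let $\Y(x,z)$ be the finite set of $Y$ with $d_Y(x,z)>K+2\eta$. Let $h_Y(x,z)$ be the midpoint of the values of $h_Y$ on $\pi_Y(x)\times\pi_Y(z)$, and define
$$
H_K(x,z)=\sum_{Y\in\Y(x,z)}h_Y(x,z)\ .
$$
This is invariant and antisymmetric. Each $Y$ contributes a bounded amount to
$$
H_K(x_1,x_2)+H_K(x_2,x_3)+H_K(x_3,x_1)\ ,
$$
and it contributes zero if two of the sets $\pi_Y(x_i)$ coincide. To bound the defect, it therefore suffices to show that such a coincidence occurs for one of any three elements of $\Y(x_1,x_2)$.

For distinct $Y,Y'\in\Y(x_1,x_2)$ write $Y<Y'$ if $\pi_Y(Y')=\pi_Y(x_2)$ and $\pi_{Y'}(Y)=\pi_{Y'}(x_1)$. One of $d_Y(x_1,Y')$ and $d_Y(x_2,Y')$ exceeds $\xi'$. Two applications of~\eqref{e:strong} give $Y<Y'$ in the first case and $Y'<Y$ in the second. So any three elements can be labelled with $Y<Y'<Y''$. Then one of $d_{Y'}(x_3,Y)$ and $d_{Y'}(x_3,Y'')$ exceeds $\xi'$, and~\eqref{e:strong} gives $\pi_Y(x_3)=\pi_Y(x_2)$ or $\pi_{Y''}(x_3)=\pi_{Y''}(x_1)$, as required.

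Part (a) is immediate from the definition. For (b), fix $x$ and let $M=\sup_Yd_Y(x,gx)$, which is finite by (P2). Suppose that $gY\neq Y$, and put $P_j=\pi_Y(g^jx)$. Then $\diam(P_{j-1}\cup P_j)\leq M$. By~\eqref{e:strong}, either $d_Y(g^jx,gY)\leq\xi'$, or $\pi_{gY}(g^jx)=\pi_{gY}(Y)$, that is, $P_{j-1}=\pi_Y(g^{-1}Y)$. So every $P_j$ is within $M+\xi'$ of $\pi_Y(gY)$ or of $\pi_Y(g^{-1}Y)$. As consecutive $P_j$ are close, the diameter of their union is bounded in terms of $M$ and $\xi'$. This proves (b) if $g$ fixes at most one element of $\Y$.

If $g$ fixes $Y_1\neq Y_2$, and $gY=Y$, choose $Y_i\neq Y$. Then $d_Y(x,g^mx)\leq 2d_Y(x,Y_i)$, which is bounded independently of $m$ and $Y$ by (P2). So $\hat h_Y(g)=0$, and $\hat H_K(g)=0$ for large $K$.
\end{proof}

The construction is natural. If a group permutes finitely many projection systems, preserving the family $h_Y$, then the sum of their $H_K$ is an invariant quasi-cocycle on the product of their vertex sets.

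\section{Free splittings}\label{s:split}

Let $A$ be a free group of finite rank at least $2$. A splitting of $A$ is a minimal action, with trivial edge stabilisers, on a simplicial tree which is not a point. It is considered up to equivariant homeomorphism. Its vertex stabilisers are proper free factors. If they are all trivial, we call it a free tree. When lengths are needed we choose a simplicial structure and give all edges length one. A collapse is an equivariant map which shrinks some orbits of edges of a subdivision to points. A pointed splitting is a pair $(T,p)$ with $p\in T$.

Let $\cS(A)$ and $\cP(A)$ be the graphs whose vertices are the splittings and the pointed splittings, and whose edges are the collapses. Every splitting is a collapse of a free tree, and the free trees span a connected subgraph~\cite{CV}. So both graphs are connected. The actions of $\Out(A)$ on $\cS(A)$ and of $\Aut(A)$ on $\cP(A)$ have finitely many orbits of edges, and the Nielsen generators fix vertices. Thus Lemma~\ref{l:cocycle} applies. We denote by $Q_0(\Out(A))$ and $Q_0(\Aut(A))$ the spaces of homogeneous quasi-homomorphisms which vanish on all vertex stabilisers of these actions.

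A transvection of $F_k$ is an automorphism conjugate to some $x_k\mapsto x_kw$ with $w\in F_{k-1}$. This includes $x_k\mapsto wx_k$. We embed $\Aut(F_{k-1})$ in $\Aut(F_k)$ by letting it fix $x_k$, and we write $\ad_w$ for conjugation by $w$.

\begin{lem}\label{l:stab}
A homogeneous quasi-homomorphism on $\Aut(F_k)$ or $\Out(F_k)$ lies in $Q_0$ if and only if it vanishes on $\Aut(F_{k-1})$ and on all transvections.
\end{lem}
\begin{proof}
These elements fix pointed splittings. Conversely, an element which fixes a splitting has a power which fixes a collapse with one orbit of edges and acts trivially on the quotient graph. Take a lift to $\Aut(F_k)$ which fixes a vertex; in the pointed case we already have one. In a suitable basis, each power of this lift preserves $F_i$ for some $i<k$. Moreover, either $i=k-1$ and $x_k$ is mapped into $F_ix_kF_i$, or $\langle x_{i+1},\ldots,x_k\rangle$ is mapped to its conjugate by an element of $F_i$. In both cases each power is a product of at most $2k$ transvections and two elements conjugate into $\Aut(F_{k-1})$.
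\end{proof}

\subsection{Twisting around a filling element}

We call $w\in A$ filling if it lies in no proper free factor, chiral if no automorphism inverts it, and root-free if it is not a proper power. Let $\lambda(w)$ be the least word length in the $\Aut(A)$-orbit of $w$. A filling element is hyperbolic in every splitting, and so its axis meets every orbit of edges. We denote its fixed points in $\partial A$ by $w^\pm$.

An oriented edge $e$ of a splitting determines an open and closed subset of $\partial A$, which we call a half-space. It is the set of limit points of $\{a\in A: ap\text{ lies in front of }e\}$, for any vertex $p$. Two half-spaces $U,V$ of the same splitting are nested, that is, one of $U\cap V$, $U\cap V^c$, $U^c\cap V$, $U^c\cap V^c$ is empty. A $w$-half-space is a half-space of any splitting which contains $w^+$ but not $w^-$. These come from the forward edges of the axes of $w$.

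We now measure twisting around $w$, in the spirit of Clay--Pettet~\cite{CP}. Whitehead graphs were used for closely related purposes in~\cite{BM} and~\cite{BBW}.

\begin{lem}\label{l:theta}
If $w$ is filling, there is a real function $\theta$ on the set of $w$-half-spaces such that $\theta(wV)=\theta(V)+1$ and
$$
\theta(V)\geq\theta(U)+2\quad\Longrightarrow\quad V\subset U\quad\Longrightarrow\quad\theta(V)\geq\theta(U)\ .
$$
\end{lem}
\begin{proof}
Choose a basis in which $w$ has length $\lambda=\lambda(w)$. Then the Whitehead graph of $w$, which records the turns taken by its axis in the Cayley tree, is connected and has no cut vertex~\cite{W,St2}. Call the half-spaces of the Cayley tree cones. Given a half-space $V$, call a cone mixed if it meets both $V$ and $V^c$. Let $Z(V)$ be the set of edges both of whose cones are mixed.

We claim that $Z(V)$ cannot contain $\lambda+1$ consecutive edges of the axis of $w$. Since $V$ is open and closed, there is a minimal mixed cone, given by an edge $e$. At the terminal vertex of $e$, the cones in the directions other than $\bar e$ are not mixed. Some of them lie in $V$ and some in $V^c$. The Whitehead graph remains connected after removing $\bar e$. So a translate of the axis passes through this vertex in two directions $b$ and $c$, whose cones lie in $V$ and in $V^c$ respectively. If the claim were false, then $b$ and $c$ would belong to $Z(aV)$ for some $a\in A$. Both cones would meet $aV$ and $aV^c$, and $V$ and $aV$ would not be nested. This proves the claim.

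Let $C_i\supset C_{i+1}$ be the cones of the consecutive forward edges of the axis, so that $wC_i=C_{i+\lambda}$. For a $w$-half-space $V$, let $s$ be maximal with $V\subset C_s$, and $t$ minimal with $C_t\subset V$. The edges with index strictly between $s$ and $t$ belong to $Z(V)$. Hence $t-s\leq\lambda+1\leq2\lambda$, and $\theta(V)=s/\lambda$ has the required properties.
\end{proof}

\begin{prop}\label{p:word}
There is a universal constant $D_0$ with the following property. For every root-free chiral filling $w\in A$ there is a $\varphi_w\in Q_0(\Aut(A))$ with $D(\varphi_w)\leq D_0$ and $\varphi_w(\ad_w)=1$. Moreover, $\varphi_w(\ad_u)=0$ for every root-free filling $u$ with $\lambda(u)\leq\lambda(w)$ which is not in the orbit of $w$ or $w^{-1}$.
\end{prop}
\begin{proof}
For $w$-half-spaces put $\tau(U,V)=\max\{j: V\subset w^jU\}$ and
$$
h_w(U,V)=\tfrac12\bigl(\tau(U,V)-\tau(V,U)\bigr)\ .
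$$
This involves no choices, and by Lemma~\ref{l:theta} it is within $\frac32$ of $\theta(V)-\theta(U)$. Let $Y_w$ be the graph whose vertices are the $w$-half-spaces, two of them being adjacent if $|h_w|\leq3$. It is connected, with $d(U,V)\leq|\theta(U)-\theta(V)|+1$. The function $h_w$ has defect at most $5$, and $|h_w|\leq6d$.

For a pointed splitting $(T,p)$, let $p_w$ be the point on the axis of $w$ nearest to $p$. Let $\pi_w(T,p)\in Y_w$ be given by the edge leaving $p_w$ in the forward direction. Moving $p_w$ by at most $j$ periods, $j$ an integer, changes $\theta$ by at most $j$. A collapse replaces our edge by the first surviving forward edge, and so changes $\theta$ by at most $1$.

For a root-free filling $u\neq w^{\pm1}$, let $\pi_w(u)$ consist of all $\pi_w(T,p)$ with $T$ a free tree and $p$ on the axis of $u$. We first show that
\begin{equation}\label{e:overlap}
\lambda(u)\leq\lambda(w)\quad\Longrightarrow\quad\diam\pi_w(u)\leq9\ .
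\end{equation}
In a free tree $T$, let $V_T^\pm$ be the forward half-space at the projection of $u^\pm$ to the axis of $w$. Then $u^\pm\in w^{-1}V_T^\pm\setminus V_T^\pm$. By Lemma~\ref{l:theta}, $\theta(V_T^\pm)$ changes by less than $3$ when $T$ is changed. Now choose a Cayley tree in which $u$ has translation length $\lambda(u)$. Since $u$ and $w$ do not commute, the overlap of their axes is shorter than the sum of their translation lengths, hence shorter than two periods of $w$. For this tree $|\theta(V_T^+)-\theta(V_T^-)|\leq2$. In any free tree, and for $p$ on the axis of $u$, the number $\theta(\pi_w(T,p))$ lies between $\theta(V_T^-)$ and $\theta(V_T^+)$. So $\theta$ varies by at most $8$ on $\pi_w(u)$, which gives~\eqref{e:overlap}.

Let $W$ be the $\Aut(A)$-orbit of $w$. By chirality it contains no pair of mutually inverse elements. We claim that the graphs $Y_v$, $v\in W$, form a projection system with constant $20$. Axiom (P0) is~\eqref{e:overlap}. Fix a free tree $T$, and let $u\neq v$ in $W$. For any $p\in T$, either $p_v$ lies in the projection of the axis of $u$, or $p_u$ lies in the projection of the axis of $v$. Taking $p$ on a third axis gives (P1). Next, fix points $p,p'$ on the axes of $u,u'\in W$. If $d_{Y_v}(u,u')>20$, then $[p,p']$ contains a full period of the axis of $v$. This leaves only finitely many $v$, and proves (P2).

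Let $\varphi_w=\hat H_K$ be given by Proposition~\ref{p:ext}, for a universal $K\geq27$. Part (a), with $x\in Y_w$, gives $\varphi_w(\ad_w)=\hat h_w(\ad_w)=1$.

Let $z=(T,p)$ be a pointed free tree. Choose $v\in W$ whose axis passes through $p$, and put $x=\pi_v(z)$. For every $v'\in W$, the projection of $x$ to $Y_{v'}$ contains $\pi_{v'}(z)$. So part (a) shows that $\varphi_w(g)=0$ whenever $\pi_{v'}(z)$ and $\pi_{v'}(g^mz)$ are at distance at most $9$ for all $v'$ and $m$. If $g$ fixes a pointed splitting, this holds for any $z$ collapsing to it. If $g=\ad_u$ with $u$ as in the statement, it holds by~\eqref{e:overlap} when $p$ is on the axis of $u$.
\end{proof}

\subsection{Free factors of corank one}\label{ss:corank}

Let $F=F_n$ with $n\geq3$, and write $F=A*\langle x\rangle$. The factor $A$ determines $x$ up to replacing it by an element of $Ax^{\pm1}A$. So the splitting $S_A$ with vertices $gA$, and with edges from $gA$ to $gxA$, depends only on the conjugacy class of $A$. It has two invariant orientations.

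For each orientation, $F$ acts simply transitively on the positive edges. Attach to each positive edge a copy of the graph of pointed splittings of the stabiliser of its initial vertex. These copies are then canonically identified with each other. We obtain two graphs, one for each orientation, and we let
$$
Y_A\cong\cP(A)\times\cP(A)
$$
be their product, with the maximum metric. The group $\Out(F)$ acts on the disjoint union of the $Y_A$, taken over all conjugacy classes. An automorphism of $A$, extended by $x\mapsto x$, acts diagonally on $Y_A$.

Let $T$ be a splitting of $F$ in which $A$ is not elliptic, and let $T_A$ be the minimal subtree of $A$. Let $J^\pm\subset T_A$ be the nearest point projection of $x^{\pm1}T_A$. This is the intersection of the two subtrees if they meet, and a point otherwise. Define
$$
\pi_A(T)=\bigl\{\bigl((T_A,p^+),(T_A,p^-)\bigr):p^\pm\in J^\pm\bigr\}\subset Y_A\ ,
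$$
and $d_A(T,T')=\diam(\pi_A(T)\cup\pi_A(T'))$. Forgetting the base points gives the projection studied in~\cite{BFe2}; compare also~\cite{HH,SS}. The two factors play symmetric roles, so in proofs we consider only $J=J^+$.

\begin{lem}\label{l:lip}
The diameter of $\pi_A(T)$ is at most $2$. If $T$ collapses to $T'$, and $A$ is not elliptic in $T'$, then $d_A(T,T')\leq5$.
\end{lem}
\begin{proof}
Suppose that every edge of $T_A$ lies in an $A$-translate of $J$. Then every edge of $gT_A$ lies in $gaxT_A$ for some $a\in A$. So a given edge $e$ of $T_A$ lies in $gT_A$ for infinitely many cosets $gA$, of the form $a_1xa_2x\cdots a_kxA$. But edge stabilisers are trivial, so $gA\mapsto Ag^{-1}e$ injects these cosets into the finite set of edges of $T_A/A$. This is a contradiction.

Thus $J$ contains no edge from some $A$-orbit of edges. Collapsing all other edges of $T_A$ sends $J$ to a point, and gives a common collapse of all $(T_A,p)$ with $p\in J$. For the second assertion, note that the collapse $T\to T'$ restricts to a collapse $T_A\to T'_A$, and maps $J$ into the corresponding subset of $T'_A$.
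\end{proof}

For a free tree $T$, let $v(T)$ be the number of edges of $T/F$, and $v_A(T)$ that of $T_A/A$. The next lemma plays the role of Lemma~3.1 of~\cite{BFe2}.

\begin{lem}\label{l:long}
Let $f\colon T'\to T$ be an equivariant $1$-Lipschitz map of free trees. If $v_A(T)\geq20n\,v(T')$, then $d_A(T,T')\leq6$.
\end{lem}
\begin{proof}
Put $v=v(T')$. By bounded cancellation (\cite{BFH}, Lemma~3.1), $f$ maps each segment $[a,b]$ into the $v$-neighbourhood of $[f(a),f(b)]$, and likewise for lines. We also use that a point within $v$ of two intersecting subtrees is within $v$ of their intersection. A branch point of $T'_A$ is the centre of three points of $\partial A$, so its image is within $v$ of a branch point of $T_A$.

Choose $\zeta\in x\partial A$, and let $p\in T_A$ and $p'\in T'_A$ be its projections. They lie in the respective sets $J$. The point $f(p')$ is within $v$ of $T_A$. Choose $\zeta_1,\zeta_2\in\partial A$ so that the line between them in $T$ contains $p$. In $T'$, the two lines from $\zeta_i$ to $\zeta$ contain $p'$. In $T$, these lines intersect in the ray $[p,\zeta)$. So $f(p')$ is within $v$ of this ray, and therefore within $v$ of $p$.

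Let $M\subset T_A$ consist of the branch points and the orbit $Ap$, and define $M'\subset T'_A$ in the same way. Modulo $A$, the set $M$ cuts $T_A$ into at most $3n-5$ arcs. So one of these arcs, say $\alpha$, is longer than $6v$. Let $m$ be its midpoint, and let $\bar f$ be $f$ followed by the projection to $T_A$. Every point of $\bar f(M')$ is within $v$ of $M$, hence further than $2v$ from $m$.

Colour each point of $M'$ by the component of $T_A\setminus\{m\}$ containing its image. For $a\in A$, the colour of $ap'$ is the component containing $ap$, so both colours occur. If two points have the same colour, the segment between their images stays further than $2v$ from $m$. By bounded cancellation, all points of $M'$ between them have that colour too. Hence exactly one arc $\alpha'$ of $T'_A\setminus M'$ has endpoints of different colours. It partitions $Ap'$ in the same way as $\alpha$ partitions $Ap$.

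Collapse all arcs outside the orbits of $\alpha$ and $\alpha'$, and give the remaining ones length one. The two resulting pointed splittings have the same length function $a\mapsto d(p,ap)$, and so they are equal, see~\cite{Ch}. Thus $(T_A,p)$ and $(T'_A,p')$ are at distance at most $2$, and Lemma~\ref{l:lip} completes the proof.
\end{proof}

If $A$ and $B$ are non-conjugate free factors of corank one, then no splitting has both of them elliptic, because $2(n-1)>n$. So we can define the projection of $Y_B$ to $Y_A$ to be $\pi_A(S_B)$.

\begin{thm}\label{t:proj}
The graphs $Y_A$ form a projection system for $\Out(F_n)$.
\end{thm}
\begin{proof}
Axiom (P0) is Lemma~\ref{l:lip}. For (P2), fix $B$ and $C$, and choose free trees $T$ and $T'$ collapsing to $S_B$ and $S_C$. After subdividing $T'$, there is an equivariant $1$-Lipschitz map $T'\to T$. Only finitely many conjugacy classes $A$ have $v_A(T)<20n\,v(T')$. For all others, apart from $B$ and $C$, Lemmas~\ref{l:lip} and~\ref{l:long} give $d_A(S_B,S_C)\leq16$.

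For (P1) it suffices, by Lemma~\ref{l:lip}, to bound
$$
\mu(T)=\min\{d_A(T,S_B),d_B(T,S_A)\}
$$
in terms of $n$, for all free trees $T$ and all non-conjugate $A$ and $B$. We first show that
\begin{equation}\label{e:near}
\mu(T)\leq5\,d_{\cS(F)}(T,S_A)+10\ .
\end{equation}
Follow a geodesic from $T$ to $S_A$ up to the first splitting $U$ in which one of the two factors is elliptic. Call this factor $C$. The quotient of $U$ is a loop at $C$, an edge from $C$ to a cyclic vertex group, or an edge from $C$ to a loop. The first of these is $S_C$, and the second is a collapse of one of the third kind. So $U$ is joined to $S_C$ by a path of length at most $2$ along which $C$ stays elliptic. The other factor is elliptic nowhere on the resulting path from $T$ to $S_C$, and Lemma~\ref{l:lip} gives~\eqref{e:near}.

By symmetry we may assume that $v_A=v_A(T)\leq v_B(T)$. Consider the immersion of $\Gamma_A=T_A/A$ into $\Gamma=T/F$. If it is injective, then collapsing its image shows that $T$ is within distance $3$ of $S_A$, and we are done by~\eqref{e:near}. So assume that it is not injective.

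Then $T_A$ meets $xT_A$. Otherwise we could attach the bridge between them to $\Gamma_A$ as an arc. The resulting graph maps to $\Gamma$ by a homotopy equivalence, which is locally injective except possibly at the turn formed by the two ends of the arc. Folding these ends as far as they agree gives an immersion. An immersion which is surjective on fundamental groups is injective, contrary to our assumption.

So there are vertices $p,p'\in T_A$ with $p=xp'$. Identifying their images in $\Gamma_A$ gives a graph $\Gamma_0$ with $v_A$ edges, and a homotopy equivalence $\Gamma_0\to\Gamma$ which maps edges to edges. By Stallings~\cite{St1} it factors as
$$
\Gamma_0\to\Gamma_1\to\cdots\to\Gamma_k=\Gamma\ ,
$$
where each map folds one pair of edges. The graph $\Gamma_A$ immerses onto each $\Gamma_j$. So the universal covers $T_j$ are minimal, and are free trees. Joining the two vertices by an edge, instead of identifying them, shows that $T_0$ is within distance $2$ of $S_A$. A partial fold shows that $T_j$ is within distance $2$ of $T_{j+1}$.

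If $v(T)>v_A/20n$, put $i=k$. Otherwise choose $i$ with $v(T_i)=\lfloor v_A/20n\rfloor$, and apply Lemma~\ref{l:long} to $T_i\to T$, for both $A$ and $B$. In either case
$$
\mu(T)\leq\mu(T_i)+6\qquad\text{and}\qquad v(T_i)\geq v_A/40n\ .
$$
The second inequality shows that some edge $e$ of $\Gamma_i$ has at most $40n$ preimages in $\Gamma_0$. For $j\leq i$, let $U_j$ be obtained from $T_j$ by collapsing all edges which do not lie over $e$. A fold of two such edges does not change $U_j$. There are fewer than $40n$ other folds, and each moves $U_j$ a distance of at most $4$. Therefore $d_{\cS(F)}(T_i,S_A)\leq160n+4$, and~\eqref{e:near} bounds $\mu(T_i)$.
\end{proof}

\section{Outer automorphism groups}\label{s:out}

Fix $n\geq3$. For $k<n$ we regard $G_k=\Aut(F_k)$ as a subgroup of $G_n=\Out(F_n)$. A Nielsen transvection is a product of two involutions, so $G_n$ has a finite generating set of torsion elements. The conjugates of these generators define a bi-invariant word metric. On a set which is bounded in this metric, the torsion length and all homogeneous quasi-homomorphisms are bounded, and so is the commutator length wherever it is finite.

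\begin{lem}\label{l:trans}
Let $w\in F_{n-1}$. If $w$ is not filling, or not chiral, then the powers of $\rho_w$ form a bounded set. For all $w$, and all $\varphi\in Q(G_n)$, the element $\ad_w\in G_{n-1}$ satisfies $\varphi(\ad_w)=2\varphi(\rho_w)$.
\end{lem}
\begin{proof}
For $\alpha\in G_{n-1}$ we have $\alpha\rho_w\alpha^{-1}=\rho_{\alpha(w)}$. If $w$ is not filling, we may assume $w\in F_{n-2}$. Then $w^mx_{n-1}$ is primitive, and $\rho_w^m=\rho_{w^mx_{n-1}}\rho_{x_{n-1}}^{-1}$ is a product of two conjugates of fixed elements. If $\alpha(w)=w^{-1}$, then $\rho_w^{2m}=(\rho_w^m\alpha\rho_w^{-m})\alpha^{-1}$. Finally, in $G_n$ the element $\ad_w$ equals $x_n\mapsto w^{-1}x_nw$. This is the product of $\rho_w$ with its conjugate by $x_n\mapsto x_n^{-1}$, and these two factors commute.
\end{proof}

Put $Q_{n-1}=Q_0(\Aut(F_{n-1}))$, and $Q_k=Q_0(\Out(F_k))$ for the other $k$ with $2\leq k\leq n$. We regard elements of $Q_k$ as functions on $G_k$. Let $N_k\subset Q(G_n)$ be the subspace of those $\varphi$ which vanish on $G_k$. Then $N_1=Q(G_n)$ and $N_n=0$.

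\begin{thm}\label{t:main}
Let $n\geq3$.
\begin{itemize}
\item[(a)] Every $\varphi\in Q_k$ extends to a homogeneous quasi-homomorphism on $\Out(F_n)$ of defect at most $C_nD(\varphi)$, where $C_n$ depends only on $n$.
\item[(b)] For $2\leq k\leq n$, restriction to $G_k$ gives an isomorphism $N_{k-1}/N_k\cong Q_k$. In particular~\eqref{e:sum} holds.
\item[(c)] A homogeneous quasi-homomorphism on $\Aut(F_{n-1})$ extends to $\Out(F_n)$ if and only if it vanishes on all transvections of $F_{n-1}$.
\end{itemize}
\end{thm}
\begin{proof}
(a) We may assume that $k<n$ and, after scaling, that $D(\varphi)=1$. Write $\varphi=\hat h$ as in Lemma~\ref{l:cocycle}. By invariance, $h$ is defined on $\cS(A)$, or on $\cP(A)$ if $k=n-1$, for every free group $A$ of rank $k$. We construct an extension $E_K\varphi$ for every $K$ larger than a constant depending only on $n$. Its defect is bounded in terms of $n$ and $K$.

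For $k=n-1$, equip each $Y_A$ with the average of the functions $h$ on its two factors. Put $E_K\varphi=\hat H_K$, using Theorem~\ref{t:proj}. The group $G_{n-1}$ preserves $Y_{F_{n-1}}$ and acts on it diagonally. Proposition~\ref{p:ext}(a), with $x$ in this graph, shows that $E_K\varphi$ extends $\varphi$.

For $k\leq n-2$ we use the Main Theorem of~\cite{BFe2}. It says that the conjugacy classes of free factors of rank $k$ can be coloured equivariantly with finitely many colours, so that the graphs $\cS(A)$ of each colour form a projection system. Up to a uniformly bounded error, the projection of $\cS(B)$ to $\cS(A)$ is $T_A$, for any free tree $T$ such that $B$ is carried by a subgraph of $T/F_n$. Let $E_K\varphi$ be the homogeneous quasi-homomorphism defined by the sum of the $H_K$ over all colours.

The group $G_k$ fixes the splitting $S$ with one vertex group $F_k$ and $n-k$ loops. Choose a free tree $T$ collapsing to $S$, and a base vertex $x$ in each of the projection systems. The maps $T'\mapsto T'_A$ do not increase distances on the connected graph of free trees. So the distance from $T_A$ to the projection of $x$ is bounded independently of $A$. If $A$ is not conjugate to $F_k$, it is not elliptic in $S$. For $g\in G_k$, both $T_A$ and $(gT)_A$ then collapse to the minimal subtree of $A$ in $S$. Thus $d_{\cS(A)}(x,gx)$ is bounded independently of such $A$ and $g$. For large $K$, Proposition~\ref{p:ext}(a) gives $E_K\varphi(g)=\varphi(g)$ for all $g\in G_k$ which preserve the colours. By homogeneity the same holds on all of $G_k$.

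(b) and (c). The transvections of $F_{n-1}$ are conjugate in $G_n$ to elements $\rho_w$ with $w$ not filling. By Lemma~\ref{l:trans}, every element of $Q(G_n)$ vanishes on them.

Let $\varphi\in Q(G_{n-1})$ vanish on these transvections, and let $w\in F_k$ with $k\leq n-2$. Conjugation of $F_{n-1}$ by $w^m=(w^mx_{n-1})x_{n-1}^{-1}$ is a product of two conjugations by primitive elements, and all of those are conjugate in $G_{n-1}$. Conjugation of $F_k$ alone by $w^m$ differs from it by at most $2n$ transvections. Hence $\varphi$ vanishes on the inner automorphisms of $F_k$.

It now follows from Lemma~\ref{l:stab} that, if $k\leq n-1$ and $\varphi$ vanishes on $G_{k-1}$, its restriction to $G_k$ lies in $Q_k$. Subtracting extensions given by (a), successively for $k=2,\ldots,n-1$, proves (c). Finally, an element of $N_{n-1}$ vanishes on all $\rho_w$ by Lemma~\ref{l:trans}, so it lies in $Q_n$ by Lemma~\ref{l:stab}. Thus restriction maps $N_{k-1}$ to $Q_k$ for every $k$. Its kernel is $N_k$, and it is onto by (a).
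\end{proof}

We turn to Dehn twists. Such a twist is given by a finite graph of groups decomposition of $F_n$ with cyclic edge groups, together with an element of each edge group. It is the product of the commuting twists along the individual edges. Every element of linear growth has a power which is a Dehn twist~\cite{KLV}.

By theorems of Shenitzer~\cite{Sh} and Swarup~\cite{Sw}, the twist along a single edge is conjugate either to some $\rho_w$, or to an automorphism which fixes $F_i$ and conjugates $x_{i+1},\ldots,x_n$ by some $w\in F_i$, as in $x_j\mapsto w^{-1}x_jw$.

Let $V$ be the real vector space generated by symbols $[w]$, for $w\in F_{n-1}$, subject to
$$
[\alpha(w)]=[w]\ \ (\alpha\in\Aut(F_{n-1}))\ ,\qquad[w^m]=m[w]\ ,\qquad[w]=0\ \text{ if $w$ is not filling}\ .
$$
It has a basis of root-free chiral filling elements, one for each class under automorphisms and inversion. Assign to the twist along a single edge the vector $[w]$ in the first case above, $2[w]$ in the second case if $i=n-1$, and $0$ if $i<n-1$. For a Dehn twist $g$, let $\chi(g)\in V$ be the sum of these vectors over all edges. The following proof shows that it depends only on $g$.

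\begin{thm}\label{t:Dehn}
For each $n\geq3$ there is an $\epsilon_n>0$ such that every Dehn twist $g\in\Out(F_n)$ satisfies the following. If $\chi(g)\neq0$, then
$$
\|g\|_C\geq\epsilon_n\qquad\text{and}\qquad\|g\|_T\geq2\epsilon_n\ .
$$
If $\chi(g)=0$, then the torsion lengths of the powers of $g$ are bounded, and so are their commutator lengths whenever they are finite.
\end{thm}
\begin{proof}
Let $\varphi\in Q(G_n)$. By Lemma~\ref{l:trans}, $[w]\mapsto\varphi(\rho_w)$ is a well-defined linear form on $V$. A twist of the second kind is a product of $2(n-i)$ commuting conjugates of $\rho_w$, and $w$ does not fill $F_{n-1}$ if $i<n-1$. So the value of our linear form on $\chi(g)$ is $\varphi(g)$.

Suppose that $\chi(g)\neq0$. Write $\chi(g)=\sum m_j[w_j]$ in the above basis, with non-zero integers $m_j$, and with $\lambda(w_1)$ maximal. By Theorem~\ref{t:main}, the quasi-homomorphism $\varphi_{w_1}$ of Proposition~\ref{p:word} has an extension $\varphi$ of defect at most $C_nD_0$. By Lemma~\ref{l:trans},
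$$
\varphi(g)=\frac12\sum_jm_j\varphi_{w_1}(\ad_{w_j})=\frac{m_1}{2}\ .
$$
Now~\eqref{e:length} gives the lower bounds, with $\epsilon_n=1/(4C_nD_0)$.

Suppose that $\chi(g)=0$. In the bi-invariant metric, conjugation by a fixed element moves all points a bounded distance. Let $t$ be the twist along one edge. Either its powers are bounded, or there is a basis element $[w]$ and an integer $c$ such that the vector of $t$ is $c[w]$ and $t^m$ stays at bounded distance from $\rho_w^{cm}$. As the twists along the edges commute, we can group together those with the same $w$. In each group the integers $c$ add up to zero. So the powers of $g$ form a bounded set.
\end{proof}

This is the counterpart for $\Out(F_n)$ of the estimates for Dehn twists in~\cite{EK,K}. The handedness of a twist on an oriented surface is replaced by the chirality of a word. Chiral filling words exist in every rank at least $2$. Indeed, there are non-zero $\Aut$-invariant homogeneous quasi-homomorphisms on free groups~\cite{BM,FW}, and these vanish on all other words.

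\begin{ex}
Let $w=a^2b^2a^3b^4\in F_2$. Apart from multiple edges its Whitehead graph is a $4$-cycle, so $w$ is filling. Each of the substitutions $a\mapsto ab^{\pm1}$ and $b\mapsto ba^{\pm1}$ increases its cyclic length. By Whitehead's theorem~\cite{W}, every cyclic word of the same length in its orbit arises by permuting and inverting the generators. The cyclic sequence $(2,2,3,4)$ differs from its reverse, so $w$ is chiral. Therefore
$$
a\mapsto a\ ,\qquad b\mapsto b\ ,\qquad c\mapsto ca^2b^2a^3b^4
$$
has positive stable commutator and torsion lengths in $\Out(F_3)$. After adding a fourth generator, the torsion lengths of its powers become bounded.
\end{ex}

Finally we consider arbitrary elements. After passing to a power, we may assume that $g$ preserves all the colours used in the proof of Theorem~\ref{t:main}, and acts trivially on $H_1(F_n;\Z/3)$. We then call $g$ pure.

If $g$ preserves the conjugacy class of a free factor $A$ of rank $k$, it has a restriction $g_A\in\Out(A)$. For $k\neq n-1$ and $\varphi\in Q_k$ the number $\varphi(g_A)$ is well-defined. If $k=n-1$ and $F_n=A*\langle x\rangle$, a pure $g$ has two distinguished representatives preserving $A$, one mapping $x$ into $xA$ and the other mapping it into $Ax$. For $\varphi\in Q_{n-1}$, let $\varphi(g_A)$ be the average of the values of $\varphi$ on their restrictions to $A$. For $\varphi\in Q_k$ put
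$$
\varphi[g]=\sum_A\varphi(g_A)\ ,
$$
where $A$ runs over the $g$-invariant conjugacy classes of free factors of rank $k$. By Proposition~\ref{p:ext}(b), only finitely many terms are non-zero. For $k=n$ the sum is just $\varphi(g)$.

\begin{thm}\label{t:crit}
A pure element $g\in\Out(F_n)$ has positive stable commutator length if and only if $\varphi[g]\neq0$ for some $k$ and some $\varphi\in Q_k$.
\end{thm}
\begin{proof}
By Proposition~\ref{p:ext}(b), we can choose a single $K$ such that $E_K\varphi(g)=\varphi[g]$ for all $k<n$ and all $\varphi\in Q_k$. With~\eqref{e:length} this shows that the condition is sufficient. Conversely, let $\psi\in Q(G_n)$. Subtracting extensions as in the proof of Theorem~\ref{t:main}, with this value of $K$, we obtain
$$
\psi=E_K\varphi_2+\cdots+E_K\varphi_{n-1}+\varphi_n\ ,\qquad\varphi_k\in Q_k\ .
$$
So $\psi(g)=\sum_k\varphi_k[g]$. If all these terms vanish for every $\psi$, then $\|g\|_C=0$ by~\cite{B}.
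\end{proof}

For $k\neq n-1$ the condition has a geometric form. Handel--Mosher~\cite{HM1,HM2} proved that $\cS(F_k)$ is hyperbolic, and that an element is loxodromic if it has a filling attracting lamination and has bounded orbits otherwise. Let $\ell$ denote the stable translation length on this graph. Following Bestvina--Fujiwara~\cite{BFu}, write $f\sim f'$ for loxodromic elements if arbitrarily long segments of a quasi-axis of $f$ have translates which follow a quasi-axis of $f'$, in the same direction and at uniformly bounded distance.

\begin{cor}\label{c:crit}
Suppose that $g$ is pure and preserves no conjugacy class of free factors of corank one. Then $\|g\|_C=0$ if and only if, for every $k$ and every loxodromic $f\in\Out(F_k)$,
$$
\sum_{g_A\sim f}\ell(g_A)=\sum_{g_A\sim f^{-1}}\ell(g_A)\ .
$$
\end{cor}
\begin{proof}
The sums are finite, because by the proof of Proposition~\ref{p:ext}(b) each colour has at most one $A$ with $g_A$ loxodromic. By the Lipschitz bound in Lemma~\ref{l:cocycle}, every $\varphi\in Q_0(\Out(F_k))$ vanishes on elements with bounded orbits, and $\varphi/\ell$ is constant on each equivalence class of loxodromic elements. So the equalities imply $\varphi[g]=0$.

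If an equality fails, then $f\not\sim f^{-1}$. Counting copies of a sufficiently long segment of the quasi-axis of $f$ gives a $\varphi\in Q_0(\Out(F_k))$ with $\varphi(f)\neq0$, which vanishes on any prescribed finite set of loxodromic elements inequivalent to $f^{\pm1}$; see~\cite{BFu}, Proposition~5 and its proof. Taking this set to consist of the remaining loxodromic $g_A$, we get $\varphi[g]\neq0$.
\end{proof}

This has the same shape as the criterion of~\cite{BBF2} for mapping class groups, with invariant free factors in place of the subsurfaces of the Nielsen--Thurston decomposition.

\begin{rem}
If a pure $g$ has polynomial growth, only $k=n-1$ can contribute in Theorem~\ref{t:crit}. So $\|g\|_C=0$ unless $g$ preserves exactly one conjugacy class of free factors of corank one. We have made the contribution of such a factor explicit only for Dehn twists. We also do not know whether the uniform lower bound of Theorem~\ref{t:Dehn} holds for all elements of positive stable commutator length, as it does in mapping class groups~\cite{BBF2}.
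\end{rem}

\end{document}
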